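\documentclass[11pt,leqno]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,algorithm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumption}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Round}{\operatorname{Round}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\prox}{\operatorname{prox}}
\newcommand{\diag}{\operatorname{diag}}

\title{The exact approximation threshold for sparse generalized eigenvalue problems of low rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

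\begin{abstract}
The sparse generalized eigenvalue problem maximizes $x^TAx/x^TBx$ over vectors with at most $s$ nonzero entries. First-order algorithms are known to reach its critical points. We determine how much of the global optimum can be guaranteed in polynomial time when $A$ has bounded rank, as in sparse Fisher discriminant analysis and best subset regression. If $B$ has condition number $\kappa$ and the output may have $r\ge s$ nonzero entries, the answer is exactly $\min\{1,r/(\kappa s)\}$, unless $\mathrm{P}=\mathrm{NP}$. A proximity-gradient algorithm with deterministic rounding approaches this ratio, and any larger ratio is NP-hard, already for $A$ of rank one. In particular, $\kappa s$ is the sharp number of nonzero entries needed to match the best $s$-sparse solution of a least squares problem. This proves a conjecture of Axiotis and Sviridenko, previously known only under a small-set expansion hypothesis, and gives the optimal constant. The same threshold holds for rank constraints. The main tool is an unconditional analogue of the small-set expansion hypothesis for orthogonal projectors.
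\end{abstract}

\noindent\textbf{Key words.} fractional optimization, sparse generalized eigenvalue problem, first-order algorithms, subset selection, hardness of approximation

\smallskip
\noindent\textbf{AMS subject classifications.} 90C26, 90C32, 68Q17, 65K05

\section{Introduction}\label{sec:intro}
A sparse fractional optimization problem seeks the best value of a ratio among the vectors with few nonzero entries. A central example is the sparse generalized eigenvalue problem (SGEP)
\begin{equation}\label{eq:sgep}
\Lambda_s:=\max\{R(x):\|x\|_0\le s\},\qquad R(x):=\frac{x^TAx}{x^TBx},
\end{equation}
where $A$ and $B$ are positive semidefinite $n\times n$ matrices, $B$ is positive definite on the sparse vectors under consideration, and $R(0):=0$. In many applications $A$ has low rank. The rank is at most the number of classes in sparse Fisher discriminant analysis, and at most the number of slices in sparse sliced inverse regression \cite{TWLZ}. If $B=X^TX$ and $A=aa^T$ with $a=X^Tb$, then
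\[
\Lambda_s=\|b\|_2^2-\min\{\|Xx-b\|_2^2:\|x\|_0\le s\},
\]
so the case of rank one contains best subset regression.

In this paper we ask what fraction of $\Lambda_s$ an efficient algorithm can guarantee. As usual in sparse optimization, the algorithm may use $r\ge s$ nonzero entries. We say that it has \emph{ratio} $c$ if it always returns $x$ with $\|x\|_0\le r$ and $R(x)\ge c\Lambda_s$. The answer depends on $r/s$ and on the condition number $\kappa$ of $B$.

We first recall the known algorithms. Zhang and Li \cite{ZL} developed the proximity-gradient-subgradient algorithm for a general class of fractional problems. For SGEP they proved R-linear convergence to a critical point from any initial point, and to a global solution from a nearby one. The truncated Rayleigh flow method \cite{TWLZ} also needs a good initial point. A restarted truncated power method has a global guarantee for $B=I$ in a statistical model \cite{KSTZ}. For rank one, worst-case guarantees come from sparse regression, where they hold even with restricted condition numbers. Forward selection has ratio $1-e^{-1/\kappa}$ for $r=s$ \cite{DK}. Ratios arbitrarily close to one are reached with $r=O(\kappa^2s)$ by hard thresholding \cite{JTK}, with $r$ about $2\kappa s$ by the thresholding operators of Liu and Barber \cite{LB}, and with $r=O(\kappa s)$ by the regularized method of Axiotis and Sviridenko \cite{AS}.

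Less is known about lower bounds. The classical hardness results for sparse regression \cite{Nat,FKT} do not control the condition number. Axiotis and Sviridenko conjectured that no polynomial-time algorithm matches the $s$-sparse optimum with $r=O(\kappa^{1-\delta}s)$ for a fixed $\delta>0$ \cite[Conjecture 27]{AS}. Lin, Mirrokni and Woodruff \cite{LMW} recently deduced this from a version of the small-set expansion hypothesis \cite{RS}. To our knowledge, neither a proof from $\mathrm{P}\ne\mathrm{NP}$ nor the exact threshold was known.

We obtain matching upper and lower bounds. The contributions are the following.
\begin{itemize}
\item For $A$ of rank one, we relax \eqref{eq:sgep} to a fractional problem in the class of \cite{ZL} and show that \emph{every} critical point of the relaxation can be rounded to a vector with ratio $\min\{1,r/(\kappa s)\}$. A first-order algorithm attains this ratio up to a factor $1-\varepsilon$ in $O(\kappa/\varepsilon)$ iterations, and it extends to any fixed rank (Theorems \ref{thm:critical} and \ref{thm:pgra}, Corollary \ref{cor:rank}). For singular $B$, a bound of $(2\kappa+1)s$ entries holds with a restricted condition number.
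\item For all fixed $1\le\rho<\kappa$ and $r=\lfloor\rho s\rfloor$, every ratio larger than $\rho/\kappa$ is NP-hard (Theorem \ref{thm:hard}). Hence no polynomial-time algorithm has a better worst-case ratio than the first-order algorithm, unless $\mathrm{P}=\mathrm{NP}$. The proof rests on an unconditional version of the small-set expansion hypothesis in which an orthogonal projector replaces the random walk matrix (Theorem \ref{thm:gap}).
\item We deduce the conjecture of \cite{AS} from $\mathrm{P}\ne\mathrm{NP}$, with the lower bound $\kappa s$. We also obtain the optimal ratio for subset selection, the same threshold for rank constraints, and NP-hardness of approximating sparse principal component analysis within any factor below two.
\end{itemize}

The paper proceeds as follows. Section \ref{sec:prelim} fixes notation and recalls two known tools. Section \ref{sec:relax} studies the relaxed problem and its critical points, and Section \ref{sec:pgra} analyzes the algorithm. Section \ref{sec:hard} proves the lower bound. Section \ref{sec:appl} gives the applications, and Section \ref{sec:concl} lists what remains open.

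\section{Notation and preliminaries}\label{sec:prelim}
We write $\N_n:=\{1,\dots,n\}$ and denote the standard basis vectors by $e_i$. The number of nonzero entries of $x$ is $\|x\|_0$, and $x$ is \emph{$s$-sparse} if $\|x\|_0\le s$. The all-ones vector is $\one$, and $\one_S$ is the indicator vector of a set $S$. For $M\succeq0$ we put $\|x\|_M^2:=x^TMx$. For a convex function $f$, we let $\prox_f(x)$ be the minimizer of $f+\frac12\|\cdot-x\|_2^2$. For a differentiable function $h$, we let
\[
D_h(w,u):=h(w)-h(u)-\ip{\nabla h(u)}{w-u}.
\]
Throughout, $r\ge s\ge1$ are integers. All our reductions are deterministic. They therefore exclude deterministic polynomial-time algorithms unless $\mathrm{P}=\mathrm{NP}$, and randomized ones unless $\mathrm{NP}\subseteq\mathrm{BPP}$.

\subsection{The $s$-support norm}
With the convention $0/0=0$, define
\[
f_s(u):=\min\Big\{\sum_{i=1}^n\frac{u_i^2}{p_i}:\ p\in[0,1]^n,\ \sum_{i=1}^np_i\le s\Big\}.
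\]
This is the square of the $s$-support norm \cite{AFS,MPS}. It is convex, $f_s(tu)=t^2f_s(u)$ for all $t\in\R$, and the proximity operator of any positive multiple of $f_s$ can be computed in $O(n\log n)$ operations \cite{MPS}.

If $\|u\|_0>r$, let $\theta_r(u)$ be the unique $\theta>0$ with
\begin{equation}\label{eq:theta}
\sum_{i=1}^n\min\{1,|u_i|/\theta\}=r.
\end{equation}
Otherwise let $\theta_r(u):=0$. This level splits $u$ into a head and a tail, which we measure by
\[
H_r(u):=\sum_{|u_i|\ge\theta_r(u)}u_i^2,\qquad T_r(u):=\theta_r(u)\sum_{|u_i|<\theta_r(u)}|u_i|.
\]
Both quantities are homogeneous of degree two. The next lemma shows that $f_s$ overcharges the tail by a factor of at least $r/s$. Its proof is in Appendix \ref{app:norm}.

\begin{lemma}\label{lem:norm}
For every $u\in\R^n$:
\begin{enumerate}[\upshape(i)]
\item $f_s(u)\ge\|u\|_2^2$, with equality if and only if $u$ is $s$-sparse;
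\item $f_s(u)\ge H_r(u)+\frac rs\,T_r(u)$.
\end{enumerate}
\end{lemma}

\subsection{Smooth label cover}
\begin{definition}
A label cover instance consists of a regular graph $(V,\mathcal E)$, integers $q$ and $q'$, and a map $\pi_{e,v}:\N_q\to\N_{q'}$ for every edge $e$ and every endpoint $v$ of $e$. A labeling $\psi:V\to\N_q$ satisfies the edge $e=\{v,v'\}$ if $\pi_{e,v}(\psi(v))=\pi_{e,v'}(\psi(v'))$.
\end{definition}

The only result from complexity theory that we use is the following theorem of Guruswami, Raghavendra, Saket and Wu \cite{GRSW}, in the form stated in \cite{BRS}. It is essential that $t$ does not depend on $\nu$.

\begin{proposition}\label{prop:lc}
For all $\zeta,\nu>0$ there are positive integers $t=t(\zeta)$, $q=q(\zeta,\nu)$ and $q'=q'(\zeta,\nu)$ for which it is NP-hard to distinguish \emph{yes-instances}, where some labeling satisfies all edges, from \emph{no-instances}, where every labeling satisfies fewer than $\zeta|\mathcal E|$ edges. This holds for instances with the following properties.
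\begin{enumerate}[\upshape(i)]
\item For every $v\in V$ and distinct $i,i'\in\N_q$, at most a fraction $\nu$ of the edges $e$ at $v$ have $\pi_{e,v}(i)=\pi_{e,v}(i')$.
\item Every fiber $\pi_{e,v}^{-1}(j)$ has at most $t$ elements.
\item For every $\delta>0$, any set of $\delta|V|$ vertices contains both endpoints of at least $\delta^2|\mathcal E|/2$ edges.
\end{enumerate}
\end{proposition}

\section{A relaxed fractional problem and its critical points}\label{sec:relax}
In this section $A=aa^T$ with $a\ne0$. We are given numbers $0<\alpha\le\beta$ with $B_{ii}\le\beta$ for all $i$, and we put
\[
\kappa:=\frac\beta\alpha,\qquad \gamma:=\min\Big\{1,\frac{r}{\kappa s}\Big\}.
\]
We work under one of two assumptions. The second allows $B$ to be singular.

\begin{assumption}\label{as:pd}
$B\succeq\alpha I$.
\end{assumption}

\begin{assumption}\label{as:res}
$B\succeq0$, $x^TBx\ge\alpha\|x\|_2^2$ for all $(r+s)$-sparse $x$, and $r\ge(2\kappa+1)s$.
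\end{assumption}

Under Assumption \ref{as:pd} one may take $\kappa$ to be the condition number of $B$. It can often be taken smaller, because $\beta$ only has to bound the diagonal.

The numerator of the reciprocal ratio is $x^TBx=\alpha\|x\|_2^2+x^T(B-\alpha I)x$. We replace $\|x\|_2^2$ by $f_s$ and drop the sparsity constraint:
\begin{equation}\label{eq:relax}
\min\Big\{F(u):=\frac{\alpha f_s(u)+u^T(B-\alpha I)u}{(a^Tu)^2}:\ a^Tu\ne0\Big\}.
\end{equation}
This is a fractional form of the perspective, or Boolean, relaxation of sparse regression \cite{DCL,PWE}. By Lemma \ref{lem:norm}(i), its numerator $u^TBu+\alpha(f_s(u)-\|u\|_2^2)$ is positive for $u\ne0$. Thus \eqref{eq:relax} lies in the class of \cite{ZL}, whose notion of a critical point reads as follows.

\begin{definition}\label{def:critical}
A vector $u$ with $a^Tu\ne0$ is a critical point of $F$ if
\[
0\in\alpha\,\partial f_s(u)+2(B-\alpha I)u-2F(u)(a^Tu)\,a .
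\]
\end{definition}

By homogeneity, each ratio can be studied through a single parametric function. Let
\begin{equation}\label{eq:hQ}
h(u):=u^T(B-\alpha I)u-2a^Tu,\qquad Q:=h+\alpha\|\cdot\|_2^2,\qquad \Phi:=h+\alpha f_s .
\end{equation}
Then $D_h(w,u)=(w-u)^T(B-\alpha I)(w-u)$. For $r$-sparse $x$ we have $\min_{t\in\R}Q(tx)=-R(x)$, and hence
\begin{equation}\label{eq:RQ}
R(x)\ge-Q(x).
\end{equation}
Let $w^\star$ minimize $Q$ over the $s$-sparse vectors. The same identity and Lemma \ref{lem:norm}(i) give
\begin{equation}\label{eq:wstar}
\Phi(w^\star)=Q(w^\star)=-\Lambda_s,\qquad \alpha\|w^\star\|_2^2\le(w^\star)^TBw^\star=\Lambda_s .
\end{equation}

Algorithm \ref{alg:round} turns a dense vector into an $r$-sparse one. It is a greedy form of Brewer's procedure for sampling without replacement \cite{Brewer}. Its analysis is close to Maurey's sampling argument \cite{Pisier}, which was applied to sparse optimization in \cite{SSZ}. Since no index is chosen twice, the norm of the output is known exactly. This is what yields the sharp constant.

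\begin{algorithm}
\caption{The rounding procedure $x=\Round(u;h)$}\label{alg:round}
\begin{tabular}{lp{0.82\textwidth}}
Step 0. & Set $x\leftarrow u$ and $\theta:=\theta_r(u)$. If $\theta=0$, return $x$. Otherwise set $J\leftarrow\{i:0<|u_i|<\theta\}$ and $m\leftarrow r-|\{i:|u_i|\ge\theta\}|$.\\
Step 1. & For each $i\in J$, form $x^{(i)}$ from $x$ by replacing $x_i$ with $\theta\sign(x_i)$ and multiplying every $x_j$, $j\in J\setminus\{i\}$, by $(m-1)\theta/(m\theta-|x_i|)$.\\
Step 2. & Choose $i\in J$ minimizing $h(x^{(i)})$. Set $x\leftarrow x^{(i)}$, $J\leftarrow J\setminus\{i\}$ and $m\leftarrow m-1$. If $m=0$, return $x$. Otherwise go to Step 1.
\end{tabular}
\end{algorithm}

\begin{lemma}\label{lem:round}
Let $\tilde h$ be differentiable and satisfy $D_{\tilde h}(w,u)\le\|w-u\|_M^2$ for all $w,u$, where $M\succeq0$ and $M_{ii}\le\mu$ for all $i$. Then $x=\Round(u;\tilde h)$ is $r$-sparse, and
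\[
\|x\|_2^2=H_r(u)+T_r(u),\qquad \tilde h(x)\le\tilde h(u)+\mu T_r(u).
\]
\end{lemma}

\begin{proof}
The case $\theta=0$ is trivial, so let $\theta>0$. Whenever Step 1 is entered, $m$ is a positive integer and
\begin{equation}\label{eq:inv}
0<|x_j|<\theta\quad(j\in J),\qquad \sum_{j\in J}|x_j|=m\theta .
\end{equation}
Initially this follows from \eqref{eq:theta} and $\|u\|_0>r$. It is preserved for $m\ge2$, because the factor in Step 1 then lies in $(0,1)$ and reduces the sum over $J\setminus\{i\}$ to $(m-1)\theta$. For $m=1$ the factor is zero. Let $m_0$ be the initial value of $m$, so that $T_r(u)=m_0\theta^2$. The output consists of the head of $u$ and $m_0$ entries of magnitude $\theta$. This proves the first two claims.

It remains to show that each pass increases $\tilde h$ by at most $\mu\theta^2$. For $i\in J$ put
\[
d^i:=\theta\sign(x_i)e_i,\qquad p_i:=\frac{|x_i|}{m\theta},\qquad c_i:=\frac{m(\theta-|x_i|)}{m\theta-|x_i|}\in(0,1].
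\]
By \eqref{eq:inv} the $p_i$ sum to one. Let $\bar d:=\sum_{i\in J}p_id^i=\frac1m\sum_{i\in J}x_ie_i$. Comparing coordinates shows that $x^{(i)}-x=c_i(d^i-\bar d)$. Since $c_i\le1$,
\[
\frac{\tilde h(x^{(i)})-\tilde h(x)}{c_i}\le\ip{\nabla\tilde h(x)}{d^i-\bar d}+\|d^i-\bar d\|_M^2 .
\]
The average of the right-hand side with weights $p_i$ is $\sum_ip_i\|d^i\|_M^2-\|\bar d\|_M^2\le\mu\theta^2$. Hence $\tilde h(x^{(i)})-\tilde h(x)\le c_i\mu\theta^2\le\mu\theta^2$ for some $i\in J$.
\end{proof}

The cost of rounding is proportional to $T_r(u)$, so it can be paid out of the surplus in Lemma \ref{lem:norm}(ii).

\begin{lemma}\label{lem:key}
Suppose that Assumption \ref{as:pd} or Assumption \ref{as:res} holds. Let $u\in\R^n$ and $x=\Round(\gamma u;h)$. Then, for every $s$-sparse $w$,
\[
Q(x)\le\gamma\big(\Phi(u)+\min\{0,D_h(w,u)\}\big).
\]
\end{lemma}

\begin{proof}
Write $H:=H_r(u)$ and $T:=T_r(u)$. Under Assumption \ref{as:pd}, $h$ is convex and $h(0)=0$. Therefore $D_h\ge0$ and $h(\gamma u)\le\gamma h(u)$. We apply Lemma \ref{lem:round} with $M=B-\alpha I$ and $\mu=\beta-\alpha$, and then use $\gamma\le1$, $\gamma\beta\le\alpha r/s$ and Lemma \ref{lem:norm}(ii):
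\[
Q(x)\le h(\gamma u)+\gamma^2(\alpha H+\beta T)\le\gamma\Big(h(u)+\alpha H+\alpha\frac rsT\Big)\le\gamma\Phi(u).
\]

Under Assumption \ref{as:res} we have $\gamma=1$ and $\alpha r/s\ge2\beta+\alpha$. Lemma \ref{lem:round} with $M=B$ and $\mu=\beta$ gives
\[
Q(x)\le h(u)+\alpha H+(\alpha+\beta)T\le\Phi(u)-\beta T .
\]
The lemma also applies, with the same $M$, to the quadratic function $\tilde h=D_h(w,\cdot)$. It provides an $r$-sparse $\tilde x$ with $D_h(w,\tilde x)\le D_h(w,u)+\beta T$. The left-hand side is nonnegative because $w-\tilde x$ is $(r+s)$-sparse. Thus $-\beta T\le\min\{0,D_h(w,u)\}$, and the claim follows.
\end{proof}

We can now show that criticality in \eqref{eq:relax} has a global meaning for SGEP.

\begin{theorem}\label{thm:critical}
Suppose that Assumption \ref{as:pd} or Assumption \ref{as:res} holds. Let $u$ be any critical point of $F$, and put $\bar u:=u/(F(u)\,a^Tu)$. Then $x=\Round(\gamma\bar u;h)$ is $r$-sparse and $R(x)\ge\gamma\Lambda_s$.
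\end{theorem}

\begin{proof}
We have $\partial f_s(tu)=t\,\partial f_s(u)$ for $t\ne0$, so Definition \ref{def:critical} gives $-\nabla h(\bar u)\in\alpha\,\partial f_s(\bar u)$. By convexity of $f_s$, it follows that $\Phi(\bar u)+D_h(w^\star,\bar u)\le\Phi(w^\star)$. Lemma \ref{lem:key} and \eqref{eq:wstar} yield $Q(x)\le-\gamma\Lambda_s$, and \eqref{eq:RQ} finishes the proof.
\end{proof}

\section{The proximity-gradient-rounding algorithm (PGRA)}\label{sec:pgra}
This section makes Theorem \ref{thm:critical} quantitative. We apply the proximity-gradient iteration to $\Phi$ and round the iterates, as stated in Algorithm \ref{alg:pgra}. The rounded vectors are not fed back into the iteration.

\begin{algorithm}
\caption{Proximity-gradient-rounding algorithm (PGRA) for \eqref{eq:sgep} with $A=aa^T$}\label{alg:pgra}
\begin{tabular}{lp{0.82\textwidth}}
Step 0. & Input $\alpha$, $\beta$, a number $L\ge\|B\|_2$ and an integer $K\ge1$. Set $u^0:=0$.\\
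Step 1. & For $k=0,\dots,K-1$, compute\\
& \qquad $u^{k+1}=\prox_{\frac{\alpha}{2L}f_s}\big(u^k-\frac1{2L}\nabla h(u^k)\big)$,\qquad $x^{k+1}=\Round(\gamma u^{k+1};h)$.\\
Step 2. & Return the vector $\hat x\in\{x^1,\dots,x^K\}$ with the smallest value of $Q$.
\end{tabular}
\end{algorithm}

\subsection{Convergence rate}
The first lemma is the standard estimate for this iteration. It does not require $h$ to be convex.

\begin{lemma}\label{lem:pg}
If $D_h(w,u)\le L\|w-u\|_2^2$ for all $w,u$, then for every $w\in\R^n$,
\[
\sum_{k=1}^{K}\Phi(u^k)+\sum_{k=0}^{K-1}D_h(w,u^k)\le K\Phi(w)+L\|w\|_2^2 .
\]
\end{lemma}

\begin{proof}
The function $m_k(w):=\Phi(w)-D_h(w,u^k)+L\|w-u^k\|_2^2$ majorizes $\Phi$. It is strongly convex with modulus $2L$, and $u^{k+1}$ minimizes it. Hence $\Phi(u^{k+1})\le m_k(w)-L\|w-u^{k+1}\|_2^2$. Summing over $k$ proves the lemma.
\end{proof}

\begin{theorem}\label{thm:pgra}
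Let $A=aa^T$, and suppose that Assumption \ref{as:pd} or Assumption \ref{as:res} holds. Then the output of PGRA is $r$-sparse and satisfies
\[
R(\hat x)\ge\Big(1-\frac{L}{\alpha K}\Big)\min\Big\{1,\frac r{\kappa s}\Big\}\Lambda_s .
\]
\end{theorem}

\begin{proof}
We use Lemma \ref{lem:key} with $w=w^\star$, bounding the minimum by $D_h(w^\star,u^k)$ for $k<K$ and by zero for $k=K$. Since $D_h(w^\star,u^0)\ge0$, Lemma \ref{lem:pg} and \eqref{eq:wstar} give
\[
K\,Q(\hat x)\le\gamma\Big(\sum_{k=1}^K\Phi(u^k)+\sum_{k=1}^{K-1}D_h(w^\star,u^k)\Big)\le\gamma\Big(-K\Lambda_s+\frac L\alpha\Lambda_s\Big).
\]
The claim follows from \eqref{eq:RQ}.
\end{proof}

Thus $K=\lceil L/(\alpha\varepsilon)\rceil$ iterations lose only a factor $1-\varepsilon$. If $\alpha I\preceq B\preceq\beta I$, we can take $K=\lceil\kappa/\varepsilon\rceil$. In general we can take $L=n\beta$. For fixed $\kappa$ and $\varepsilon$ the running time is polynomial in the bit model as well. Indeed, $f_s$ is piecewise quadratic, so each iteration applies a rational affine map of polynomial size. Within Algorithm \ref{alg:round}, the entries in $J$ are always the original entries times one common factor, which is determined by \eqref{eq:inv}.

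\subsection{Matrices of bounded rank}
We pass to higher rank by searching over a net, a standard device for low-rank problems \cite{APD}. Let $A=CC^T$ with $C\in\R^{n\times d}$, let $\varepsilon\in(0,1)$, and let $\mathcal N$ be a $\sqrt\varepsilon$-net of the unit sphere of $\R^d$. One may take $|\mathcal N|\le(3/\sqrt\varepsilon)^d$.

\begin{corollary}\label{cor:rank}
Suppose that Assumption \ref{as:pd} or Assumption \ref{as:res} holds. Run PGRA with $K=\lceil L/(\alpha\varepsilon)\rceil$ and $a=C\xi$ for each $\xi\in\mathcal N$. Then one of the outputs satisfies $R(\hat x)\ge(1-\varepsilon)^2\min\{1,r/(\kappa s)\}\Lambda_s$.
\end{corollary}

\begin{proof}
Let $x^\star$ solve \eqref{eq:sgep}. Some $\xi\in\mathcal N$ satisfies $\ip{\xi}{C^Tx^\star}\ge(1-\varepsilon/2)\|C^Tx^\star\|_2$. For $a=C\xi$, the optimal value for the pair $(aa^T,B)$ is therefore at least $(1-\varepsilon)\Lambda_s$. Since $aa^T\preceq A$, Theorem \ref{thm:pgra} gives the result.
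\end{proof}

\section{NP-hardness of a better ratio}\label{sec:hard}
We now show that the ratio in Theorem \ref{thm:pgra} cannot be improved. The plan is to construct a subspace that almost contains the indicator vector of a set of size $s$ for a yes-instance, and is almost orthogonal to all such vectors for a no-instance.

The known obstacle is that subspaces built from label cover may contain vectors supported on a small fraction of the vertices, whether or not the instance is satisfiable; see the discussion in \cite{BGLR}. The small-set expansion hypothesis assumes such vectors away. We keep them, but make them far from flat. We encode every label by $N$ biased long codes (cf.\ \cite{DS}) of densities $2^{-1},\dots,2^{-N}$. A single label then produces entries close to $0$ or $1$ in all $N$ codes. A diffuse combination of labels produces entries of size about $2^{-\ell/2}$ in the $\ell$th code, so its mass is spread evenly over $N$ scales. Such a vector has little correlation with any indicator vector. This last fact is also the source of the logarithmic gap between eigenvalues and discrepancy in \cite{BN,BL}.

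\subsection{The subspace of a label cover instance}
Fix an integer $N\ge2$ and set, in this order,
\begin{equation}\label{eq:param}
\eta:=2^{-N-5},\qquad \zeta:=\frac{\eta^{10}}{64},\qquad t:=t(\zeta),\qquad \nu:=\frac{\eta^{10}}{1024\,t^4}.
\end{equation}
Take an instance from Proposition \ref{prop:lc} with these parameters. Following \cite{GRSW,BRS}, let $\mathcal H$ be the space of all $z=(z_v)_{v\in V}$, $z_v\in\R^q$, such that
\begin{equation}\label{eq:H}
\sum_{i\in\pi_{e,v}^{-1}(j)}z_v(i)=\sum_{i\in\pi_{e,v'}^{-1}(j)}z_{v'}(i)\qquad\text{for all } e=\{v,v'\}\in\mathcal E,\ j\in\N_{q'}.
\end{equation}
If $\psi$ satisfies all edges, then $(e_{\psi(v)})_{v\in V}\in\mathcal H$. For a no-instance, large coordinates can occur at only a few vertices. This is the decoding argument of \cite{GRSW,BRS}, which we reproduce with our constants in Appendix \ref{app:decode}.

\begin{lemma}\label{lem:decode}
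For a no-instance, let $z\in\mathcal H$ satisfy $\sum_v\|z_v\|_2^2=|V|$. Then at most $2\eta|V|$ vertices have $\|z_v\|_\infty\ge\eta$.
\end{lemma}

\subsection{A multiscale encoding}
Let $\Omega:=(\N_{2^N})^q$, and let $\E$ denote the average over $\omega\in\Omega$. For $\ell\in\N_N$ and $i\in\N_q$, define
\[
\chi_{\ell,i}(\omega):=\begin{cases}1-2^{-\ell},&\text{if }\omega_i\le2^{N-\ell},\\ -2^{-\ell},&\text{otherwise.}\end{cases}
\]
For fixed $\ell$, the functions $\chi_{\ell,1},\dots,\chi_{\ell,q}$ are independent and have mean zero. Moreover,
\begin{equation}\label{eq:chi}
\E\chi_{\ell,i}^4\le\E\chi_{\ell,i}^2=2^{-\ell}(1-2^{-\ell}).
\end{equation}
We index the coordinates of $\R^n$ by the quadruples $(v,\ell,j,\omega)$ with $v\in V$, $\ell\in\N_N$, $j\in\N_{2^\ell}$ and $\omega\in\Omega$. The index $j$ only repeats the $\ell$th code $2^\ell$ times. Define the linear map $\Gamma:\mathcal H\to\R^n$ and the sparsity level $s$ by
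\[
(\Gamma z)(v,\ell,j,\omega):=\sum_{i=1}^qz_v(i)\chi_{\ell,i}(\omega),\qquad s:=N|V||\Omega|.
\]
Let $P$ be the orthogonal projector onto $\Gamma\mathcal H$. For fixed $N$ we have $n=O(|V|)$, and $P$ is a rational matrix computable in polynomial time. The next two lemmas treat the two kinds of instance.

\begin{lemma}\label{lem:yes}
For a yes-instance there is a set $S$ with $|S|=s$ and $\|P\one_S\|_2^2\ge(1-1/N)s$.
\end{lemma}

\begin{proof}
Let $\psi$ satisfy all edges, let $z_v:=e_{\psi(v)}$, and let
\[
S:=\{(v,\ell,j,\omega):\omega_{\psi(v)}\le2^{N-\ell}\}.
\]
Each pair $(v,\ell)$ contributes $2^\ell\cdot2^{-\ell}|\Omega|$ elements, so $|S|=s$. The entries of $\one_S-\Gamma z$ at scale $\ell$ all equal $2^{-\ell}$. Hence
\[
\|(I-P)\one_S\|_2^2\le\|\one_S-\Gamma z\|_2^2=|V||\Omega|\sum_{\ell=1}^N2^\ell4^{-\ell}\le\frac sN .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:no}
For a no-instance, every set $S$ with $|S|\le s$ satisfies $\|P\one_S\|_2^2\le338\,s/N$.
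\end{lemma}

\begin{proof}
We may assume $\mathcal H\ne\{0\}$. Let $z\in\mathcal H$ be nonzero and put $\sigma_v:=\|z_v\|_2$. Scale $z$ so that $\sum_v\sigma_v^2=|V|$. Let $y:=\Gamma z$ and $Y_{v,\ell}:=\sum_iz_v(i)\chi_{\ell,i}$. Independence and \eqref{eq:chi} give
\begin{equation}\label{eq:moments}
\E Y_{v,\ell}^2=2^{-\ell}(1-2^{-\ell})\sigma_v^2,\qquad \E Y_{v,\ell}^4\le3\cdot4^{-\ell}\sigma_v^4+2^{-\ell}\|z_v\|_\infty^2\sigma_v^2 .
\end{equation}
In particular,
\begin{equation}\label{eq:ynorm}
\|y\|_2^2=|\Omega|\sum_v\sigma_v^2\sum_{\ell=1}^N(1-2^{-\ell})\ge\frac s2 .
\end{equation}

Put $\lambda:=N^{-1/2}$. Separating the entries of $y$ at the level $\lambda$, we obtain
\begin{equation}\label{eq:split}
\ip{\one_S}{y}\le\lambda s+|\Omega|\sum_{v\in V}\sum_{\ell=1}^N\tau_{v,\ell},\qquad \tau_{v,\ell}:=2^\ell\,\E\big[|Y_{v,\ell}|\,\one_{\{|Y_{v,\ell}|>\lambda\}}\big].
\end{equation}
The expectation in $\tau_{v,\ell}$ is at most $(\E Y_{v,\ell}^2)^{1/2}$ and at most $\lambda^{-3}\E Y_{v,\ell}^4$. By \eqref{eq:moments},
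\begin{equation}\label{eq:two}
\tau_{v,\ell}\le2^{\ell/2}\sigma_v,\qquad \tau_{v,\ell}\le\lambda^{-3}\big(3\cdot2^{-\ell}\sigma_v^4+\|z_v\|_\infty^2\sigma_v^2\big).
\end{equation}

First let $\|z_v\|_\infty<\eta$. We use the first bound in \eqref{eq:two} for the scales with $2^\ell\le\sigma_v^2/\lambda^2$. They contribute at most $(1-2^{-1/2})^{-1}\sigma_v^2/\lambda\le4\sigma_v^2/\lambda$. For the remaining scales we use the second bound, whose first terms sum to at most $6\sigma_v^2/\lambda$. Therefore
\[
\sum_{\ell=1}^N\tau_{v,\ell}\le\Big(\frac{10}\lambda+\frac{N\eta^2}{\lambda^3}\Big)\sigma_v^2 .
\]

Next let $W$ be the set of vertices with $\|z_v\|_\infty\ge\eta$. Lemma \ref{lem:decode} gives $|W|\le2\eta|V|$. By the first bound in \eqref{eq:two}, the Cauchy--Schwarz inequality and \eqref{eq:param},
\[
\sum_{v\in W}\sum_{\ell=1}^N\tau_{v,\ell}\le4\cdot2^{N/2}\sum_{v\in W}\sigma_v\le4\cdot2^{N/2}\sqrt{2\eta}\,|V|=|V| .
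\]

We insert both estimates into \eqref{eq:split}. Since $\eta N\le1$,
\[
\frac{\ip{\one_S}{y}}s\le\lambda+\frac{10}{N\lambda}+\frac{\eta^2}{\lambda^3}+\frac1N\le\frac{13}{\sqrt N}.
\]
With \eqref{eq:ynorm} this gives $\ip{\one_S}{y}\le13\sqrt{2s/N}\,\|y\|_2$. By homogeneity, the last inequality holds for all $y\in\Gamma\mathcal H$. The choice $y=P\one_S$ proves the lemma.
\end{proof}

Taking $N\ge338/\varepsilon$ and combining the two lemmas with Proposition \ref{prop:lc}, we obtain the main tool of the paper.

\begin{theorem}\label{thm:gap}
For every $\varepsilon\in(0,1/2)$, given a rational orthogonal projector $P$ and a positive integer $s$, it is NP-hard to distinguish the following cases:
\begin{enumerate}[\upshape(i)]
\item $\one_S^TP\one_S\ge(1-\varepsilon)s$ for some set $S$ with $|S|=s$;
\item $\one_S^TP\one_S\le\varepsilon s$ for every set $S$ with $|S|\le s$.
\end{enumerate}
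\end{theorem}

The small-set expansion hypothesis asserts this kind of gap for the random walk matrix of a graph. Theorem \ref{thm:gap} does not prove that hypothesis, since $P$ may have negative entries. For SGEP the signs do not matter.

\subsection{The exact threshold}
\begin{theorem}\label{thm:hard}
Fix rational numbers $1\le\rho<\kappa$ and $0<\delta<(1-\rho/\kappa)/2$. For instances of \eqref{eq:sgep} with $A=\one\one^T$ and $I\preceq B\preceq\kappa I$, it is NP-hard to distinguish
\[
\Lambda_s\ge(1-\delta)s\qquad\text{from}\qquad \Lambda_{\lfloor\rho s\rfloor}\le\Big(\frac\rho\kappa+\delta\Big)s .
\]
Consequently, for $r=\lfloor\rho s\rfloor$, achieving any fixed ratio larger than $\rho/\kappa$ is NP-hard.
\end{theorem}

\begin{proof}
Apply Theorem \ref{thm:gap} with $\varepsilon:=\delta/\max\{\kappa,\lceil\rho\rceil^2\}$, and define
\[
B:=P+\kappa(I-P),\qquad\text{so that}\qquad B^{-1}\preceq P+\kappa^{-1}I .
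\]
In case (i), $\one_S^TB\one_S\le(1+\kappa\varepsilon)s$. Hence $\Lambda_s\ge R(\one_S)\ge s/(1+\kappa\varepsilon)\ge(1-\delta)s$.

In case (ii), any set $S$ with $|S|\le\rho s$ splits into $\lceil\rho\rceil$ sets of size at most $s$. The triangle inequality gives
\begin{equation}\label{eq:large}
\|P\one_S\|_2^2\le\lceil\rho\rceil^2\varepsilon s\qquad\text{whenever }|S|\le\rho s .
\end{equation}
Let $x\ne0$ be supported on such a set. Then $\one^Tx=\one_S^Tx$, and the Cauchy--Schwarz inequality yields
\[
R(x)=\frac{(\one_S^Tx)^2}{x^TBx}\le\one_S^TB^{-1}\one_S\le\|P\one_S\|_2^2+\frac{|S|}\kappa\le\Big(\delta+\frac\rho\kappa\Big)s .
\]

Finally, suppose that an algorithm has ratio $c>\rho/\kappa$. Choose $\delta$ so small that $c(1-\delta)>\rho/\kappa+\delta$. The value of its output then distinguishes the two cases.
\end{proof}

The upper and lower bounds now meet.

\begin{corollary}\label{cor:exact}
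Suppose that $\mathrm{P}\ne\mathrm{NP}$. Fix rational numbers $\kappa>1$ and $\rho\ge1$, and an integer $d\ge1$. Consider the instances of \eqref{eq:sgep} with $A=CC^T$, $C\in\mathbb Q^{n\times d}$, and $I\preceq B\preceq\kappa I$. For $r=\lfloor\rho s\rfloor$, the supremum of the ratios of polynomial-time algorithms equals $\min\{1,\rho/\kappa\}$.
\end{corollary}

\begin{proof}
No ratio exceeds one, as the instances with $s=n$ show. For $\rho<\kappa$, Theorem \ref{thm:hard} gives the upper bound. Conversely, fix $\varepsilon\in(0,1)$. If $s\le1/\varepsilon$, we enumerate all supports. Otherwise $r\ge(1-\varepsilon)\rho s$, and Corollary \ref{cor:rank}, used with a fixed rational net, gives the ratio $(1-\varepsilon)^3\min\{1,\rho/\kappa\}$.
\end{proof}

\section{Applications to related sparse optimization problems}\label{sec:appl}

\subsection{Sparse convex optimization}
Let $\varphi$ be differentiable with
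\begin{equation}\label{eq:convex}
\alpha\|w-u\|_2^2\le D_\varphi(w,u)\le\beta\|w-u\|_2^2\qquad\text{for all }w,u,
\end{equation}
and let $\kappa=\beta/\alpha$. We run PGRA with $h:=\varphi-\alpha\|\cdot\|_2^2$ and $L=\beta$. In the notation of \eqref{eq:hQ}, we then have $Q=\varphi$.

\begin{theorem}\label{thm:convex}
\leavevmode
\begin{enumerate}[\upshape(i)]
\item If $r\ge\kappa s$, then PGRA returns an $r$-sparse $\hat x$ with $\varphi(\hat x)\le\varphi(w)+\beta\|w\|_2^2/K$ for all $s$-sparse $w$.
\item For fixed $1\le\rho<\kappa$, it is NP-hard to find $x$ with
\[
\|x\|_0\le\rho s\qquad\text{and}\qquad \varphi(x)\le\min\{\varphi(w):\|w\|_0\le s\}+1,
\]
even for $\varphi(x)=\|Xx-b\|_2^2$ with rational data and $I\preceq X^TX\preceq\kappa I$.
\end{enumerate}
\end{theorem}

\begin{proof}
For (i), note that $\gamma=1$ and $D_h\ge0$. Lemma \ref{lem:round} with $M=(\beta-\alpha)I$ and Lemma \ref{lem:norm}(ii) give
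\[
\varphi(x^k)\le h(u^k)+\alpha H_r(u^k)+\beta T_r(u^k)\le\Phi(u^k).
\]
Since $\Phi(w)=\varphi(w)$, the claim follows from Lemma \ref{lem:pg}.

For (ii), we may increase $\rho$ and decrease $\kappa$ slightly so that $\rho$ and $\sqrt\kappa$ are rational. Take $P$ from the proof of Theorem \ref{thm:hard} with $\delta:=(1-\rho/\kappa)/3$. Put
\[
X:=P+\sqrt\kappa\,(I-P),\qquad b:=\delta^{-1}X^{-1}\one .
\]
Then $X^TX=B$, and the minimum of $\varphi$ over the $k$-sparse vectors is $\|b\|_2^2-\delta^{-2}\Lambda_k$ for every $k$. The two bounds in Theorem \ref{thm:hard} differ by $\delta s$. The corresponding values of $\varphi$ thus differ by $s/\delta>1$.
\end{proof}

All restricted condition numbers of $X^TX$ are at most $\kappa$. A support bound $c\,\kappa^{1-\delta}s$ with fixed $c,\delta>0$ contradicts part (ii) once $\kappa$ is large. Hence the conjecture of Axiotis and Sviridenko holds if $\mathrm{P}\ne\mathrm{NP}$.

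\subsection{Subset selection}
Rescaling the features of a regression problem does not change the variance explained by any subset. It is therefore natural to measure conditioning by the smallest eigenvalue of the correlation matrix, as Das and Kempe do \cite{DK}.

\begin{corollary}\label{cor:subset}
Fix a rational $\lambda\in(0,1)$, and suppose that the correlation matrix of the features has smallest eigenvalue at least $\lambda$. For every fixed $\varepsilon>0$, one can select in polynomial time at most $s$ features that explain at least $\lambda-\varepsilon$ times as much variance as the best $s$ features. Achieving the factor $\lambda+\varepsilon$ is NP-hard.
\end{corollary}

\begin{proof}
Normalize the features, to sufficient rational accuracy, and apply Theorem \ref{thm:pgra} with $r=s$, $\beta=1$ and $\alpha$ close to $\lambda$. For the converse, take $\rho=1$ and $\kappa=1/\lambda$ in Theorem \ref{thm:hard}. If $\Delta$ is the diagonal part of $B$, then $\Delta^{-1/2}B\Delta^{-1/2}\succeq\Delta^{-1}\succeq\lambda I$.
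\end{proof}

The factor $\lambda$ exceeds the factor $1-e^{-\lambda}$ of forward selection. The latter, however, needs only a bound on sparse eigenvalues.

\subsection{Rank constraints}
For $n\times n$ matrices we read \eqref{eq:convex} in the Frobenius norm. In PGRA we apply $f_s$ and the rounding procedure to the vector of singular values.

\begin{corollary}\label{cor:lowrank}
Theorem \ref{thm:convex} remains true for functions of a matrix, with the rank in place of $\|\cdot\|_0$.
\end{corollary}

\begin{proof}
The function $f_s$ of the singular values is the square of a unitarily invariant norm, and its proximity operator is obtained from a singular value decomposition \cite{MPS}. Thus Lemma \ref{lem:pg} still holds. With the singular vectors of an iterate fixed, the map from singular values to matrices is a linear isometry. Hence Lemma \ref{lem:round} applies with $M=(\beta-\alpha)I$, and (i) follows as before.

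For (ii), let $\mathcal P$ send a matrix $Z$ to the diagonal matrix with diagonal $P\diag(Z)$. This is an orthogonal projector. We use $\mathcal B:=\mathcal P+\kappa(\mathcal I-\mathcal P)$ in place of $B$, where $\mathcal I$ is the identity map, and the identity matrix in place of $\one$. In case (i) of Theorem \ref{thm:gap}, the diagonal matrix with diagonal $\one_S$ has rank $s$ and the same value as before. In case (ii), let $Z\ne0$ have rank $k\le\rho s$, and let $U$ be the orthogonal projector onto its column space. Then $\operatorname{tr}Z=\ip UZ$, so
\[
\frac{(\operatorname{tr}Z)^2}{\ip{Z}{\mathcal BZ}}\le\ip{U}{\mathcal B^{-1}U}\le\|P\diag(U)\|_2^2+\frac k\kappa .
\]
The entries of $\diag(U)$ lie in $[0,1]$ and sum to $k$. It is therefore a convex combination of indicator vectors of sets of size $k$, and \eqref{eq:large} bounds the first term. Both estimates of Theorem \ref{thm:hard} persist, and (ii) follows.
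\end{proof}

\subsection{Sparse principal component analysis}
The case $B=I$ with $A$ of arbitrary rank is sparse principal component analysis. Chan, Papailiopoulos and Rubinstein \cite{CPR} proved that it is NP-hard to approximate within some constant close to one, and hard within every constant under the small-set expansion hypothesis. We raise the unconditional factor to two. The result also shows that the bound on the rank in Corollary \ref{cor:exact} cannot be dropped.

\begin{theorem}\label{thm:pca}
Let $B=I$, let $\rho\ge1$ be a fixed rational number, and let $r=\lfloor\rho s\rfloor$. Achieving any fixed ratio larger than $\rho/(\rho+1)$ is NP-hard.
\end{theorem}

\begin{proof}
Take $P$ from Theorem \ref{thm:gap} and put $A:=\rho P+\one\one^T/s$. In case (i), $\Lambda_s\ge\rho(1-\varepsilon)+1$. In case (ii), let $x$ be supported on a set $S$ with $|S|\le\rho s$, and put $\xi:=\one_S/\sqrt{\rho s}$. Then $x^TAx=\rho\,x^T(P+\xi\xi^T)x$. Let $G$ be the matrix obtained by appending the column $\xi$ to $P$. Since $\|\xi\|_2\le1$, inequality \eqref{eq:large} gives
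\[
\|P+\xi\xi^T\|_2=\|G^TG\|_2=\left\|\begin{pmatrix}P&P\xi\\ \xi^TP&\|\xi\|_2^2\end{pmatrix}\right\|_2\le1+\|P\xi\|_2\le1+\lceil\rho\rceil\sqrt\varepsilon .
\]
Thus $\Lambda_r\le\rho(1+\lceil\rho\rceil\sqrt\varepsilon)$. Choosing $\varepsilon$ small proves the theorem.
\end{proof}

\section{Conclusion}\label{sec:concl}
For sparse generalized eigenvalue problems of bounded rank and fixed condition number, the best polynomial-time ratio is $\min\{1,r/(\kappa s)\}$ unless $\mathrm{P}=\mathrm{NP}$, and a first-order algorithm approaches it. The same analysis identifies $\kappa s$ as the sharp sparsity and rank threshold in smooth strongly convex minimization. Two questions are not settled here. When only a restricted condition number of order $r+s$ is bounded, our results place the threshold between $\kappa s$ and $(2\kappa+1)s$. When the rank of $A$ is unbounded, we do not know whether every constant ratio is NP-hard.

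\appendix
\section{Proof of Lemma \ref{lem:norm}}\label{app:norm}
\begin{proof}
Write $\theta_s:=\theta_s(u)$ and $\theta_r:=\theta_r(u)$. We first check the known formula
\begin{equation}\label{eq:formula}
f_s(u)=\sum_{i=1}^n|u_i|\max\{|u_i|,\theta_s\}.
\end{equation}
If $u$ is $s$-sparse, the indicator of its support is an optimal $p$, and \eqref{eq:formula} holds. Otherwise let $p_i^\star:=\min\{1,|u_i|/\theta_s\}$. These numbers sum to $s$, and $p_i^\star$ minimizes $u_i^2/p_i+\theta_s^2p_i$ over $[0,1]$. For every feasible $p$ we therefore have
\[
\sum_i\frac{u_i^2}{p_i}\ge\sum_i\frac{u_i^2}{p_i^\star}+\theta_s^2\Big(s-\sum_ip_i\Big)\ge\sum_i\frac{u_i^2}{p_i^\star},
\]
which proves \eqref{eq:formula}. If $\|u\|_0>s$, then $0<|u_i|<\theta_s$ for some $i$. This gives (i).

If $\theta_r=0$, then (ii) follows from (i). Otherwise $0<\theta_r\le\theta_s$, and \eqref{eq:theta} gives
\[
r\theta_r=\sum_i\min\{\theta_r,|u_i|\}\le\sum_i\min\{\theta_s,|u_i|\}=s\theta_s .
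\]
Each term in \eqref{eq:formula} is thus at least $u_i^2$ and at least $\frac rs\theta_r|u_i|$. Using the first bound on the head and the second on the tail proves (ii).
\end{proof}

\section{Proof of Lemma \ref{lem:decode}}\label{app:decode}
\begin{proof}
At most $\eta^2|V|$ vertices have $\|z_v\|_2>1/\eta$. It therefore suffices to show that the set
\[
V':=\{v:\|z_v\|_\infty\ge\eta,\ \|z_v\|_2\le1/\eta\}
\]
has fewer than $\eta|V|$ elements. Suppose otherwise. For $v\in V'$ put
\[
I_v:=\{i:|z_v(i)|\ge\eta/2\},\qquad J_v:=\{i:|z_v(i)|\ge\eta/(4t)\}.
\]
Then $1\le|I_v|\le4/\eta^4$ and $|J_v|\le16t^2/\eta^4$.

Call an edge $e$ with both endpoints in $V'$ \emph{clean} if $\pi_{e,v}$ is injective on $J_v$ for each endpoint $v$. By Proposition \ref{prop:lc}(i), injectivity at $v$ fails for at most a fraction $\nu|J_v|^2/2\le\eta^2/8$ of the edges at $v$. Since the degrees sum to $2|\mathcal E|$, it fails for at most $\eta^2|\mathcal E|/4$ edges in total. By Proposition \ref{prop:lc}(iii), at least $\eta^2|\mathcal E|/4$ edges are clean.

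Let $e=\{v,v'\}$ be clean. Choose $i$ with $|z_v(i)|\ge\eta$, and put $j:=\pi_{e,v}(i)$. The fiber $\pi_{e,v}^{-1}(j)$ has at most $t$ elements, and only $i$ among them lies in $J_v$. Hence the common value of the two sums in \eqref{eq:H} has magnitude at least $3\eta/4$. In the fiber $\pi_{e,v'}^{-1}(j)$, at most one label lies in $J_{v'}$, and the others contribute at most $\eta/4$. So this fiber contains a label $i'\in I_{v'}$, and the pair $(i,i')\in I_v\times I_{v'}$ satisfies $e$.

Label each $v\in V'$ independently and uniformly from $I_v$, and label the other vertices arbitrarily. Each clean edge is satisfied with probability at least $\eta^8/16$. Some labeling therefore satisfies at least $\eta^{10}|\mathcal E|/64=\zeta|\mathcal E|$ edges, which is impossible for a no-instance.
\end{proof}

\end{document}
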